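# MAXIMAL ENTROPY SPANNING FORESTS WITHOUT AMENABILITY AND AT EVERY DENSITY

Claude

*Autonomous unpublished manuscript*

Sheffield proved that on an amenable quasitransitive graph the uniform spanning forest is the only invariant measure of maximal entropy on essential spanning forests. We remove amenability. On every unimodular quasitransitive graph, sofic or not, the wired uniform spanning forest is the unique maximizer of entropy among invariant essential spanning forests whose trees have at most two ends. A forest with entropy deficit $\delta$ can be coupled with it so that the density of disagreements is at most $\sqrt{8\delta}$. In the amenable case we obtain the optimal bound $\sqrt{2\delta}$, and we prove uniqueness at every edge density. It follows that the arboreal gas on $\mathbb Z^d$ has exactly one translation-invariant Gibbs measure at each activity. We also show that the arboreal gas and its free energy converge along every locally convergent sequence of bounded degree graphs.

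## 1. Introduction.

1.1. *Statement of results.* Let $G=(V,E)$ be an infinite, connected, locally finite graph. Parallel edges are allowed and loops are not. Let $\Gamma\subset\operatorname{Aut}(G)$ act quasitransitively, and assume that $\Gamma$ is *unimodular*, meaning that its closure is a unimodular group. This holds for every finitely generated group acting on its Cayley graph, and it is automatic when $G$ is amenable [5].

Choose a root $o$ among representatives of the vertex orbits, with probabilities inversely proportional to the Haar measures of their stabilizers. For a possibly random function $a$ on $E$ with $\Gamma$-invariant law, put
$$\langle a\rangle=\tfrac12\,\mathbb E\sum_{e\ni o}a(e).$$
Let $F\subset E$ have a $\Gamma$-invariant law $\mu$, and write $F_e$ for the indicator of $e\in F$. The *density* of $\mu$ is $\rho(\mu)=\langle F_e\rangle$, the number of edges per vertex. Let $U=(U_e)$ be i.i.d. uniform labels in $[0,1]$, independent of $F$. The *entropy* of $\mu$ is
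$$h(\mu)=\big\langle H\big(F_e\mid U,\ (F_f)_{f:\,U_f<U_e}\big)\big\rangle ,$$
where $H$ is Shannon entropy. This is also called random-past or percolative entropy. When $G$ is amenable, it is the usual specific entropy (Lemma 2.5).

For invariant measures $\mu$ and $\nu$, let $d(\mu,\nu)$ be the infimum of $\langle a\rangle$ over deterministic invariant functions $a$ for which some coupling $(F,F')$ of $\mu$ and $\nu$ satisfies $\mathbb P(F_e\ne F'_e)\le a(e)$ for all $e$. Clearly $d(\mu,\nu)=0$ only if $\mu=\nu$. When $G$ is amenable, the coupling can be made invariant by averaging, so $d$ is Ornstein's $\bar d$ distance.

A spanning forest is *essential* if all its trees are infinite. Let $\mathcal M$ be the set of $\Gamma$-invariant probability measures on essential spanning forests in which each tree has at most two ends. For amenable $G$ the condition on ends is automatic [22, Lemma 2.3]. Let $\mu_G$ be the wired uniform spanning forest. With $\Delta$ the graph Laplacian, let $\mathbf h=\mathbb E[(\log\Delta)(o,o)]$ be Lyons's *tree entropy* [16, 17].

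THEOREM 1.1. *We have $\mu_G\in\mathcal M$ and $h(\mu_G)=\mathbf h$, and every $\mu\in\mathcal M$ satisfies*
$$d(\mu,\mu_G)^2\le 8\,\big(\mathbf h-h(\mu)\big).$$
*In particular, $\mu_G$ is the unique measure of maximal entropy in $\mathcal M$. If $G$ is amenable, then $8$ may be replaced by $2$, and no smaller constant works for all amenable $G$.*

Neither unimodularity nor the condition on ends can be dropped (Section 3.3).

On an amenable graph, an invariant forest is essential exactly when its density is $1$. The next theorem covers all the other densities. The *arboreal gas* with activity $\beta>0$ on a finite graph $\Lambda$ gives each spanning forest $F$ probability $\beta^{|F|}/Z_\beta(\Lambda)$. A *Gibbs measure* for this model on $G$ is a measure whose restriction to each finite subgraph is a mixture of arboreal gases with boundary conditions. Here a boundary condition identifies some boundary vertices, and the forest must remain acyclic [14].

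For amenable $G$, we fix finite connected induced subgraphs $G_n=(V_n,E_n)$ increasing to $G$, whose inner vertex boundaries satisfy $|\partial G_n|/|V_n|\to0$.

THEOREM 1.2. *Let $G$ be amenable. For each $\beta>0$ there is an $\operatorname{Aut}(G)$-invariant measure $\nu_\beta$ on spanning forests such that every $\Gamma$-invariant measure $\mu$ on spanning forests satisfies*
$$d(\mu,\nu_\beta)^2\le4\Big(h(\nu_\beta)-h(\mu)+\big(\rho(\nu_\beta)-\rho(\mu)\big)\log\beta\Big).\tag{1.1}$$
*For every $\rho\in[0,1]$, exactly one $\Gamma$-invariant measure on spanning forests of density $\rho$ has maximal entropy. Moreover, $\nu_\beta$ is the only $\Gamma$-invariant Gibbs measure of the arboreal gas with activity $\beta$.*

In particular, the arboreal gas on the tori $(\mathbb Z/n\mathbb Z)^d$ converges for all $d$ and $\beta$, since its subsequential limits are invariant Gibbs measures.

At densities below $1$, we can also remove amenability when finite approximations are available. Local convergence is meant in the sense of Benjamini and Schramm [1].

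THEOREM 1.3. *Let $\Lambda_n$ be a locally convergent sequence of finite graphs with uniformly bounded degrees and $N_n$ vertices. For each $\beta>0$, the sequence $N_n^{-1}\log Z_\beta(\Lambda_n)$ converges, and the arboreal gas $A_n$ on $\Lambda_n$ converges locally. Both limits depend only on $\beta$ and the limit of $\Lambda_n$.*

*Suppose also that the $\Lambda_n$ are connected and $N_n\to\infty$. For each $\rho\in(0,1)$, there is a $\beta$ with $\mathbb E|A_n|/N_n\to\rho$. Any random spanning forests $F_n$ with $\mathbb E|F_n|/N_n\to\rho$ then satisfy $H(F_n)\le H(A_n)+o(N_n)$. If equality holds, then $F_n$ has the same local limit as $A_n$.*

We leave two questions open. For nonamenable graphs, the best constant in Theorem 1.1 is not determined. At densities below $1$, we have no uniqueness theorem for graphs without finite approximations.

1.2. *Historical overview.* Pemantle [20] constructed the uniform spanning forest. Burton and Pemantle [8] stated that it uniquely maximizes entropy on $\mathbb Z^d$-periodic graphs. Lyons [16] found an error in their argument and identified the maximal entropy on amenable graphs as $\mathbf h$. Sheffield [22] then proved uniqueness for all amenable quasitransitive graphs. His proof combines a weak Gibbs property with an entropy bound for forests having several two-ended trees. It relies on boundaries being negligible and states no stability estimate.

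The random-order formula for entropy goes back to Kieffer [15], and it gives an upper bound for sofic entropy (see [3, 19]). Mészáros [19] proved that the two entropies agree for invariant determinantal measures on sofic groups. His work, together with [16], gives $h(\mu_G)=\mathbf h$ in the sofic case. Theorem 1.1 therefore also shows that, on a Cayley graph of a sofic group, $\mu_G$ uniquely maximizes the sofic entropy of [19] in $\mathcal M$. We know of no earlier uniqueness theorem of this kind for general nonamenable graphs.

Halberstam and Hutchcroft [14] developed the Gibbs theory of the arboreal gas and noted that it was not known whether its Gibbs measure is unique. Çiçeksiz and Ravichandran [10] give a conditional criterion on $\mathbb Z^2$. Theorem 1.2 settles the translation-invariant case in every dimension. Convergence of the number of forests per vertex, on the logarithmic scale, was proved for regular graphs of large girth by Bencs and Csikvári [4]. The case $\beta=1$ of Theorem 1.3 extends this to all local limits of bounded degree, as Lyons [16] did for spanning trees.

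To prove Theorem 1.1, we reveal the edges of $F$ in random order and predict each one by its effective resistance in the network that remains. We show that the total logarithmic loss of these predictions is $\mathbf h$ for *every* $\mu\in\mathcal M$. The entropy deficit is therefore a relative entropy. Negative association converts it into a coupling, by an infinite-volume version of arguments of Marton [18] and of Pemantle and Peres [21].

Theorems 1.2 and 1.3 use the log-concavity of matroids [2, 7], through an inequality of Cryan, Guo and Mousa [11]. The principle that concentration forces uniqueness of invariant Gibbs measures appears in [9]. The finite inequalities in Lemmas 3.4 and 4.1 follow from [11] by standard methods, and we claim no novelty for them; see also [12].

## 2. Background results.

Let $D$ be the maximal degree. Orient the edges arbitrarily and put $b_e=\delta_x-\delta_y$ for $e=(x,y)$. For $F\subset E$, write $\Delta_F=\sum_{e\in F}b_eb_e^{\mathsf T}$. For a random operator $X$ on $\ell^2(V)$ with invariant law, write $\operatorname{Tr}X=\mathbb E X(o,o)$.

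The first lemma is the mass transport principle [5], with the mass of each edge split between its endpoints.

LEMMA 2.1. *Let $m\ge0$ be a diagonally $\Gamma$-invariant function on pairs of elements of $V\cup E$. Then $\mathbb E\sum_e m(o,e)=\langle\sum_v m(v,\cdot)\rangle$ and $\langle\sum_f m(\cdot,f)\rangle=\langle\sum_f m(f,\cdot)\rangle$.*

The next lemma follows from [1, Theorem 6.2 and Proposition 7.1] and [17, Theorems 3.1 and 3.7]. Its last assertion is the spectral theorem, since $\Delta_F$ has trivial kernel.

LEMMA 2.2. *We have $\mu_G\in\mathcal M$ and $0\le\mathbf h\le\log D$. If $F$ has law $\mu\in\mathcal M$, then $\rho(\mu)=1$ and, as $\eta\downarrow0$,*
$$\operatorname{Tr}\log(\eta+\Delta_F)\to0,\qquad \theta(\eta):=\eta\operatorname{Tr}(\eta+\Delta_F)^{-1}\to0 .$$

Given $\varepsilon>0$ and bounded conductances $c_e\ge0$, set
$$L_c=\varepsilon+\sum_ec_eb_eb_e^{\mathsf T},\qquad Y_c(e,f)=\sqrt{c_ec_f}\;b_e^{\mathsf T}L_c^{-1}b_f .$$
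The kernel $Y_c$ is a positive contraction. Let $Q_c$ be the associated determinantal law of a random set $T\subset E$. Write $c[f\to s]$ for $c$ with its $f$ coordinate changed to $s$.

We call a function $\varphi$ of edge sets *$w$-Lipschitz* if $w\ge0$ is finitely supported and $|\varphi(X)-\varphi(X')|\le\sum_{e\in X\triangle X'}w_e$.

LEMMA 2.3. *Suppose $c_f=1$, and let $q=Q_c(f\in T)=b_f^{\mathsf T}L_c^{-1}b_f$. Then $2/\|L_c\|\le q\le2/(2+\varepsilon)$, and the following hold.*

(a) *We have $L_{c[f\to s]}^{-1}b_f=L_c^{-1}b_f/(1+(s-1)q)$. The law $Q_{c[f\to s]}$ is $Q_c$ reweighted by the factor $s$ on the event $f\in T$.*

(b) *Put $J(f,f)=1$ and $J(f,e)=Y_c(e,f)^2/(q(1-q))$ for $e\ne f$. Then $\sum_eJ(f,e)\le2$. For $w$-Lipschitz $\varphi$, the difference $\partial_f\varphi=Q_c(\varphi\mid f\in T)-Q_c(\varphi\mid f\notin T)$ satisfies*
$$|\partial_f\varphi|\le\sum_ew_eJ(f,e).$$

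(c) *If $c\equiv1$, then $Q_c\to\mu_G$ weakly as $\varepsilon\downarrow0$.*

PROOF. The formula in (a) is the rank-one inverse formula. The bounds on $q$ follow from it and from $\|b_f\|^2=2$.

Take a large finite subgraph and join all its vertices to a new vertex by edges of conductance $\varepsilon$. By the transfer current theorem [8], the weighted spanning trees of these networks, restricted to $E$, converge to $Q_c$. This gives the reweighting in (a).

By the Feder–Mihail theorem [13], the law of $T\setminus\{f\}$ given $f\in T$ is stochastically dominated by its law given $f\notin T$. In a monotone coupling, the probability of disagreement at $e$ is the difference of the marginals, which is $J(f,e)$. Also $Y_c^2\le Y_c$ gives $\sum_{e\ne f}Y_c(e,f)^2\le q-q^2$. This proves (b).

In (c), the kernels converge strongly to the projection onto the closed span of the gradients of finitely supported functions. This projection is the kernel of $\mu_G$ [6]. □

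For $g>0$, write $\operatorname{Ent}g=\mathbb E g\log g-\mathbb Eg\log\mathbb Eg$. The following is [11, Lemma 11], rewritten with the chain rule. It applies because weighted measures on matroid bases are strongly log-concave [2, 7].

LEMMA 2.4. *Let $B$ be a random basis of a finite matroid of rank $m$, chosen with probability proportional to a product of positive weights of its elements. Obtain $B^-$ by deleting a uniformly chosen element of $B$. Then for every $g>0$,*
$$\operatorname{Ent}g(B)\le m\,\mathbb E\big[\operatorname{Ent}(g(B)\mid B^-)\big].$$

For random subsets $X,X'$ of a finite set, let $W(X,X')$ be the minimum of $\mathbb E|X\triangle X'|$ over couplings. Let $\operatorname{KL}(X\|X')$ be the relative entropy of their laws. The last lemma collects standard facts about averaging.

LEMMA 2.5. *Let $G$ be amenable. There are random elements $\gamma_n$ of the closure of $\Gamma$ such that the following hold for any random sets $X_n,X_n'\subset E_n$ independent of $\gamma_n$.*

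(a) *Every subsequential limit $\nu$ of the laws of $\gamma_nX_n$ is $\Gamma$-invariant. Along that subsequence, $\mathbb E|X_n|/|V_n|\to\rho(\nu)$ and $\limsup H(X_n)/|V_n|\le h(\nu)$.*

(b) *If $X_n=X\cap E_n$, where $X$ has an invariant law $\nu$, then the limit is $\nu$ and $H(X_n)/|V_n|\to h(\nu)$.*

(c) *If $\gamma_nX_n\to\nu$ and $\gamma_nX_n'\to\nu'$ along a subsequence, then $d(\nu,\nu')\le\liminf W(X_n,X_n')/|V_n|$ along it.*

PROOF. Fix $x\in V$ and choose $\gamma_n$ from normalized Haar measure on $\{\gamma:\gamma^{-1}x\in V_n\}$. Unimodularity and $|\partial G_n|=o(|V_n|)$ imply that the law of $\gamma_n$ is asymptotically left invariant. They also imply that $\gamma_n^{-1}e$ is asymptotically uniform on $\Gamma e\cap E_n$, and that $|\Gamma e\cap E_n|/|V_n|\to\langle\mathbf 1_{\Gamma e}\rangle$ (see [5]). This gives all the assertions not involving entropy; for (c), translate an optimal coupling.

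Expand $H(X_n)$ by the chain rule in the order given by $U$. Each term increases if we condition only on the earlier edges within distance $r$. Conditional entropy is concave in the joint law, so letting $n\to\infty$ and then $r\to\infty$ proves (a). In (b), each term is also at least the corresponding conditional entropy in the definition of $h(\nu)$. □

## 3. Proof of the main result.

3.1. *The entropy deficit as a relative entropy.* Let $F$ have law $\mu\in\mathcal M$. Put $S_t=\{e:U_e\le t\}$, and let $p_t(e)$ be the conditional probability of $e\in F$ given $S_t\setminus\{e\}$ and $F\cap(S_t\setminus\{e\})$. Then $\langle p_t\rangle=1$ and
$$h(\mu)=\int_0^1\big\langle-p_t\log p_t-(1-p_t)\log(1-p_t)\big\rangle\,dt .\tag{3.1}$$

Fix $K>1$ and $\varepsilon>0$. Let $c^t_e=KF_e$ for $e\in S_t$, and let $c^t_e=1$ otherwise. Define
$$q_t(e)=b_e^{\mathsf T}L^{-1}_{c^t[e\to1]}b_e,\qquad \tilde q_t=q_t+\frac{1-q_t}{K}.$$
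These are measurable with respect to the information that defines $p_t(e)$. By Lemma 2.3(a), changing the conductance of $e$ from $1$ to $K$ changes its inclusion probability from $q_t(e)$ to $q_t(e)/\tilde q_t(e)$.

Inversion reverses the order of positive operators. Hence $q_t$ and $\tilde q_t$ decrease to a common limit $q_t^\varepsilon$ as $K\to\infty$, and $q_t^\varepsilon$ increases to a limit $q_t^*\in[0,1]$ as $\varepsilon\downarrow0$.

LEMMA 3.1. *For almost every $t$ we have $\langle q_t^*\rangle=1$. Moreover,*
$$\mathbf h-h(\mu)=\int_0^1\Big\langle p_t\log\frac{p_t}{q_t^*}+(1-p_t)\log\frac{1-p_t}{1-q_t^*}\Big\rangle\,dt .\tag{3.2}$$

PROOF. Let $P$ be a polynomial. Then $P(L_{c^t})(o,o)$ depends on finitely many conductances, which are independent given $F$. Differentiating in $t$ gives
$$\frac d{dt}\operatorname{Tr}P(L_{c^t})=\mathbb E\sum_e\big[P(L_{c^t[e\to KF_e]})-P(L_{c^t[e\to1]})\big](o,o).$$
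The summands are bounded and vanish for $e$ far from $o$. By Lemma 2.1, the right side is the average $\langle\cdot\rangle$ of the ordinary trace of the finite-rank operator in brackets. It therefore equals
$$\Big\langle\int_1^{KF_e}b_e^{\mathsf T}P'(L_{c^t[e\to s]})\,b_e\,ds\Big\rangle .$$
All these operators have spectrum in $[\varepsilon,\varepsilon+2DK]$. Integrate in $t$ and approximate $\log$ by polynomials in $C^1$ on this interval. By Lemma 2.3(a),
$$\operatorname{Tr}\log(\varepsilon+K\Delta_F)-\operatorname{Tr}\log(\varepsilon+\Delta)=\int_0^1\big\langle\log\big(1+(KF_e-1)q_t(e)\big)\big\rangle dt .$$
The logarithm on the right is $F_e\log(K\tilde q_t)+(1-F_e)\log(1-q_t)$. We may replace $F_e$ by its conditional expectation $p_t$. Since $\langle p_t\rangle=1$, the terms $\log K$ on the two sides cancel, leaving
$$\operatorname{Tr}\log(\varepsilon+\Delta)-\operatorname{Tr}\log(\varepsilon/K+\Delta_F)=\int_0^1\big\langle-p_t\log\tilde q_t-(1-p_t)\log(1-q_t)\big\rangle dt.\tag{3.3}$$

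Let $K\to\infty$. By Lemma 2.2, the left side tends to $\operatorname{Tr}\log(\varepsilon+\Delta)$. On the right, the first term increases and the second converges boundedly. In particular, $-p_t\log q_t^\varepsilon$ is integrable.

Now let $\varepsilon\downarrow0$. The first term decreases and the second increases, so
$$\mathbf h=\int_0^1\big\langle-p_t\log q_t^*-(1-p_t)\log(1-q_t^*)\big\rangle dt.$$
Subtracting (3.1) gives (3.2).

For the first assertion, Lemma 2.1 gives
$$(1-t)\langle q_t\rangle+t\langle p_tq_t/\tilde q_t\rangle=\big\langle c_e^t\,b_e^{\mathsf T}L_{c^t}^{-1}b_e\big\rangle=1-\varepsilon\operatorname{Tr}L_{c^t}^{-1}.$$
The right side lies in $[1-\theta(\varepsilon),1]$, because $c^t_e\ge F_e$. For almost every $t$, the integrability just proved shows that $q_t^\varepsilon>0$ almost surely on $\{p_t>0\}$. Thus $\langle p_tq_t/\tilde q_t\rangle\to1$ as $K\to\infty$, and
$$1-\frac{\theta(\varepsilon)}{1-t}\le\langle q_t^\varepsilon\rangle\le1 .$$
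Let $\varepsilon\downarrow0$ along a sequence. □

LEMMA 3.2. *If $\mu=\mu_G$, then $p_t=q_t^*$ almost surely for almost every $t$. Hence $h(\mu_G)=\mathbf h$.*

PROOF. Both functions have mean $1$, so it suffices to prove $p_t\ge q_t^\varepsilon$. Fix $e$ and $t<1$, and put
$$A=F\cap(S_t\setminus\{e\}),\qquad B=S_t\setminus(F\cup\{e\}),\qquad \mathcal D(u)=\sum_{f\notin B}(b_f^{\mathsf T}u)^2 .$$
The components of $A$ are almost surely finite, because independent percolation with parameter $t<1$ destroys every ray in a tree with at most two ends.

Let $L=L_{c^t[e\to1]}$ and $u_K=L^{-1}b_e$. We have $b_e^{\mathsf T}u_K=u_K^{\mathsf T}Lu_K=q_t(e)\le1$. Therefore $\|u_K\|^2\le1/\varepsilon$, and $(b_f^{\mathsf T}u_K)^2\le1/K$ for $f\in A$. A subsequential pointwise limit $u$ as $K\to\infty$ lies in $\ell^2(V)$ and is constant on the components of $A$. By Fatou's lemma,
$$q_t^\varepsilon(e)\le2b_e^{\mathsf T}u-\mathcal D(u).$$
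The right side is continuous in $\ell^2$, and $u$ is an $\ell^2$ limit of finitely supported functions that are constant on the components of $A$. It is thus enough to show $p_t(e)\ge2b_e^{\mathsf T}v-\mathcal D(v)$ for every such function $v$.

Let $M$ be a finite set containing all edges that meet the support of $v$. In a large finite wired graph, condition the uniform spanning tree to contain $A\cap M$ and avoid $B\cap M$. By Kirchhoff's formula, the probability that it contains $e$ is the effective resistance across $e$ after contracting $A\cap M$ and deleting $B\cap M$. By the Dirichlet principle, this resistance is at least $2b_e^{\mathsf T}v-\mathcal D(v)$. Let the wired graph increase to $G$. Then let $M\uparrow E$ and apply martingale convergence. □

3.2. *From predictions to a coupling.*

LEMMA 3.3. *Every $\mu\in\mathcal M$ satisfies $d(\mu,\mu_G)\le2\int_0^1\langle|p_t-q_t^*|\rangle\,dt$.*

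PROOF. Let $\varphi$ be $w$-Lipschitz and put $g(c)=Q_c(\varphi)$ for $c\in[0,K]^E$. We first justify the identity
$$\mathbb Eg(c^1)-g(c^0)=\int_0^1\sum_f\mathbb E\big[g(c^t[f\to KF_f])-g(c^t[f\to1])\big]dt .\tag{3.4}$$
If only the edges of a finite set $M$ are revealed, and the sum is restricted to $M$, this is elementary differentiation. We must let $M\uparrow E$.

The operator $L_c^{-1}$ is a norm limit of polynomials in $L_c$, uniformly in $c$. It follows that $g$ is continuous in the product topology. It also follows that $\sum_f(b_e^{\mathsf T}L_c^{-1}b_f)^2$ converges uniformly in $c$ for each $e$. By Lemma 2.3(a), resetting $c_f$ to $1$ multiplies $L_c^{-1}b_f$ by at most $K$. Since $q(1-q)$ is bounded below, Lemma 2.3(b) now gives
$$|g(c[f\to s])-g(c[f\to1])|\le w_f+C\sum_ew_e(b_e^{\mathsf T}L_c^{-1}b_f)^2,$$
where $C$ depends only on $D$, $K$ and $\varepsilon$. The series in (3.4) therefore converges uniformly, and (3.4) follows.

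Let $\partial_f\varphi$ and $J_t(f,e)$ be as in Lemma 2.3(b) for the conductances $c^t[f\to1]$. The difference in (3.4) is $(F_fq_t/\tilde q_t-q_t)\,\partial_f\varphi$, with $q_t$ and $\tilde q_t$ evaluated at $f$. We may again replace $F_f$ by $p_t(f)$. Since
$$|p_tq_t/\tilde q_t-q_t|=(q_t/\tilde q_t)\,|p_t-\tilde q_t|\le|p_t-\tilde q_t|,$$
we obtain $|\mathbb Eg(c^1)-g(c^0)|\le\sum_ew_e\,a_{K,\varepsilon}(e)$, where
$$a_{K,\varepsilon}(e)=\int_0^1\sum_f\mathbb E\big[|p_t(f)-\tilde q_t(f)|\,J_t(f,e)\big]dt .$$
This function is $\Gamma$-invariant and does not depend on $\varphi$. By Lemmas 2.1 and 2.3(b),
$$\langle a_{K,\varepsilon}\rangle\le2\int_0^1\langle|p_t-\tilde q_t|\rangle\,dt.$$

Let $K\to\infty$ and then $\varepsilon\downarrow0$. There are finitely many edge orbits, so along subsequences $a_{K,\varepsilon}$ converges to an invariant function $a$ with $\langle a\rangle\le2\int_0^1\langle|p_t-q_t^*|\rangle dt$.

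By Lemma 2.3(c), $g(c^0)\to\mu_G(\varphi)$. A sample from $Q_{c^1}$ is a subset of $F$, and its density is $1-\theta(\varepsilon/K)$, which tends to $\rho(\mu)=1$. Thus $\mathbb Eg(c^1)\to\mu(\varphi)$. We conclude that
$$|\mu(\varphi)-\mu_G(\varphi)|\le\sum_ew_ea(e)$$
for all $w$ and all $w$-Lipschitz $\varphi$.

By Kantorovich duality, for each finitely supported $w\ge0$ some coupling satisfies $\sum_ew_e\mathbb P(F_e\ne F'_e)\le\sum_ew_ea(e)$. The set of couplings is convex and compact. The separation theorem therefore gives a single coupling with $\mathbb P(F_e\ne F'_e)\le a(e)$ for every $e$. □

PROOF OF THEOREM 1.1, GENERAL CASE. By Lemma 3.1, for almost every $t$ both $p_t$ and $q_t^*$ are probability densities with respect to $\langle\cdot\rangle$. The second term in (3.2) has mean at least $\langle q_t^*-p_t\rangle=0$. Pinsker's inequality, applied to the first term, gives
$$\int_0^1\langle|p_t-q_t^*|\rangle^2\,dt\le2\big(\mathbf h-h(\mu)\big).$$
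Now apply Lemma 3.3 and the Cauchy–Schwarz inequality. The remaining assertions are in Lemmas 2.2 and 3.2. □

3.3. *The amenable case and sharpness.* We use Herbst's argument in the following standard form. Suppose that a random subset $X$ of a finite set satisfies $\operatorname{Ent}e^{\lambda\varphi(X)}\le\sigma\lambda^2\,\mathbb Ee^{\lambda\varphi(X)}$ for all $0<\lambda<\lambda_0$ and all $\varphi$ that are $1$-Lipschitz for Hamming distance. Integration gives $\log\mathbb Ee^{\lambda(\varphi-\mathbb E\varphi)}\le\sigma\lambda^2$. The variational formula for relative entropy and Kantorovich duality then give, for every $X'$,
$$W(X',X)\le\operatorname{KL}(X'\|X)/\lambda+\sigma\lambda,\qquad0<\lambda<\lambda_0.\tag{3.5}$$

LEMMA 3.4. *If $T$ is a uniform spanning tree of a connected graph with $N$ vertices, then every random spanning tree $T'$ satisfies $W(T',T)^2\le2N\operatorname{KL}(T'\|T)$.*

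PROOF. Given $T^-$, a $1$-Lipschitz function $\varphi(T)$ ranges over an interval of length at most $2$. Hoeffding's bound gives
$$\operatorname{Ent}(e^{\lambda\varphi}\mid T^-)\le\tfrac12\lambda^2\,\mathbb E(e^{\lambda\varphi}\mid T^-).$$
By Lemma 2.4, (3.5) holds with $\sigma=N/2$ and $\lambda_0=\infty$. Optimize over $\lambda$. □

PROOF OF THEOREM 1.1, AMENABLE CASE. Each component of $(V_n,F\cap E_n)$ meets $\partial G_n$. Complete this forest to a spanning tree $T_n'$ of $G_n$ by a deterministic rule. At most $|\partial G_n|$ edges are added, so each tree arises from at most $e^{o(|V_n|)}$ forests. Lemma 2.5(b) gives $H(T_n')\ge|V_n|(h(\mu)-o(1))$.

Let $T_n$ be a uniform spanning tree of $G_n$. Then $H(T_n)/|V_n|\to\mathbf h$ by [16]. Also $\gamma_nT_n\to\mu_G$, since the free and wired forests agree on amenable quasitransitive graphs [6]. As $\operatorname{KL}(T_n'\|T_n)=H(T_n)-H(T_n')$, Lemmas 3.4 and 2.5(c) give $d(\mu,\mu_G)^2\le2(\mathbf h-h(\mu))$.

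For optimality, let $G$ be $\mathbb Z$ with each edge doubled, and let $\Gamma$ be the translations. From each pair, independently choose the upper edge with probability $\frac12+s$ and the lower edge otherwise. The case $s=0$ is $\mu_G$. For small $s>0$, the distance to $\mu_G$ is $2s$ and the entropy deficit is $2s^2+O(s^4)$. □

*The condition on ends is needed.* On the $10$-regular tree, take the union of a sample from $\mu_G$ and an independent Bernoulli$(\frac12)$ percolation. This is an invariant essential spanning forest. Conditioning on the first sample shows that its entropy is at least $(5-1)\log2>\log10\ge\mathbf h$.

*Unimodularity is needed.* Let $\Gamma$ be the stabilizer of an end of the $(b+1)$-regular tree. The action is transitive, so the definition of $h$ still makes sense. Each vertex has $b$ children. Label the levels alternately even and odd, using one fair coin, and let each vertex $v$ independently choose a uniform child $s(v)$.

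Join each even vertex $v$ to $s(v)$. Join it to each of its other children independently with probability $\frac12$, and call the children attached in this second way *leaves*. Join each odd vertex $w$ that is not a leaf to $s(w)$. Every tree is then a ray with leaves attached, so this is a $\Gamma$-invariant one-ended essential spanning forest.

Consider an edge $e$ from $v$ to its child $w$. Suppose that $v$ is even, that $w\ne s(v)$, and that the edge from $w$ to $s(w)$ has a larger label than $e$. This has probability $\frac14(1-1/b)$. On this event, $F_e$ is a fair coin given all the other choices, and those choices determine the earlier edges. The entropy is therefore at least $\frac18(b+1)(1-1/b)\log2$. For large $b$ this exceeds $\log(b+1)\ge h(\mu_G)$.

## 4. Forests of lower density.

4.1. *Finite inequalities.* Put $\Psi(x)=x\log x-x+1$. Inequality (4.1) below has the form of Wu's inequality for Poisson processes [23].

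LEMMA 4.1. *Let $\pi$ be the measure on spanning forests of a finite graph given by $\pi(I)\propto\prod_{e\in I}z_e$, where $z_e>0$. For every $g>0$,*
$$\operatorname{Ent}_\pi g\le\sum_I\sum_{e\notin I}\pi(I+e)\,g(I)\,\Psi\Big(\frac{g(I+e)}{g(I)}\Big),\tag{4.1}$$
*where terms for which $I+e$ has a cycle are omitted. If the graph has $N$ vertices and $A$ has law $\pi$, then $\operatorname{Var}|A|\le2N$, and every random spanning forest $X$ satisfies*
$$W(X,A)^2\le4N\operatorname{KL}(X\|A).\tag{4.2}$$

PROOF. Add $m^2$ free elements of weight $1/m$ to the graphic matroid, and truncate it to rank $m$. Let $B$ be the weighted random basis, and regard $g$ as a function of its set of edges. This set equals $I$ with probability proportional to
$$\binom{m^2}{m-|I|}m^{|I|}\prod_{e\in I}z_e.$$
As $m\to\infty$, the edge sets of both $B$ and $B^-$ therefore converge in law to $\pi$.

Suppose that $B^-$ has edge set $I$. The available free elements have total weight $m+O(1)$. So an edge $e$ that can be added to $I$ is the missing element with probability $z_e/(m+O(1))$. For any constant $\alpha>0$ we have $\operatorname{Ent}g\le\mathbb E[\alpha\Psi(g/\alpha)]$. Use this conditionally on $B^-$, with $\alpha=g(I)$, in Lemma 2.4. Letting $m\to\infty$ gives (4.1).

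Now take $g=e^{\lambda\varphi}$, with $\varphi$ $1$-Lipschitz and $0<\lambda<1$. If $u=\lambda(\varphi(I+e)-\varphi(I))$, then
$$g(I)\Psi(e^u)=g(I+e)(e^{-u}-1+u)\le\lambda^2g(I+e).$$
Hence $\operatorname{Ent}_\pi g\le\lambda^2\,\mathbb E[|A|\,g(A)]\le N\lambda^2\,\mathbb Eg(A)$. Letting $\lambda\to0$ gives the variance bound. Inequality (3.5) gives (4.2) when $\operatorname{KL}(X\|A)<N$. Otherwise (4.2) follows from $W\le2N$. □

For the arboreal gas $A$ on a finite graph $\Lambda$ and any random spanning forest $X$, we have
$$\operatorname{KL}(X\|A)=\log Z_\beta(\Lambda)-H(X)-\mathbb E|X|\log\beta.\tag{4.3}$$

LEMMA 4.2. *Let $A_n$ be the arboreal gas on connected graphs with $N_n\to\infty$ vertices and degrees at most $D$. If $\varrho(\beta)=\lim\mathbb E|A_n|/N_n$ exists for every $\beta>0$, then $\varrho$ takes every value in $(0,1)$.*

PROOF. The derivative of $\mathbb E|A_n|$ with respect to $\log\beta$ is $\operatorname{Var}|A_n|\le2N_n$, so $\varrho$ is continuous. Each edge is present with probability at most $\beta$, so $\varrho(\beta)\le D\beta/2$. Finally, $Z_\beta\ge\beta^{N_n-1}$ and $H(A_n)\le\frac12DN_n\log2$. Taking $X=A_n$ in (4.3) gives $(1-\varrho(\beta))\log\beta\le\frac12D\log2$. Thus $\varrho(\beta)\to1$ as $\beta\to\infty$. □

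4.2. *Amenable graphs.*

PROOF OF THEOREM 1.2. Write $\Phi(\mu)=h(\mu)+\rho(\mu)\log\beta$, and let $A_n$ be the arboreal gas on $G_n$. Apply (4.3) to $X=F\cap E_n$, where $F$ has any invariant law $\mu$ on forests. By Lemma 2.5(b),
$$\frac{\operatorname{KL}(F\cap E_n\|A_n)}{|V_n|}=\frac{\log Z_\beta(G_n)}{|V_n|}-\Phi(\mu)+o(1).\tag{4.4}$$
So $\Phi(\mu)\le\liminf|V_n|^{-1}\log Z_\beta(G_n)$.

On the other hand, let $\nu$ be any subsequential limit of $\gamma_nA_n$. By Lemma 2.5(a), $\Phi(\nu)$ is at least the upper limit of $|V_n|^{-1}\log Z_\beta(G_n)$ along that subsequence. The full sequence therefore converges, and its limit is $\Phi(\nu)$.

Now (4.2), (4.4) and Lemma 2.5(c) give $d(\mu,\nu)^2\le4(\Phi(\nu)-\Phi(\mu))$. Thus $\nu_\beta:=\nu$ is the unique maximizer of $\Phi$, and (1.1) holds. By Lemma 2.5, neither $h$ nor $\rho$ depends on the group. The maximizer for $\operatorname{Aut}(G)$ is $\Gamma$-invariant and attains the same value, so it equals $\nu_\beta$.

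Since all subsequential limits agree, $\mathbb E|A_n|/|V_n|\to\rho(\nu_\beta)$. By Lemma 4.2, each $\rho\in(0,1)$ is the density of some $\nu_\beta$. By (1.1), this measure uniquely maximizes entropy at density $\rho$.

Density $0$ forces the empty forest. In general, an invariant forest on $G$ has density $1-\mathbb E[1/|T_o|]$, where $|T_o|$ is the number of vertices in the tree of $o$. This follows from mass transport and the fact that its trees have at most two ends. So density $1$ forces an essential forest, and Theorem 1.1 applies.

The measure $\nu_\beta$ is Gibbs, as a limit of translates of the $A_n$. Conversely, let $F$ have an invariant Gibbs law $\mu$. Any boundary condition on $G_n$ conditions $A_n$ on an event containing all forests with no edge incident to $\partial G_n$. This event has probability at least $(1+\beta)^{-D|\partial G_n|}$. By convexity of relative entropy,
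$$\operatorname{KL}(F\cap E_n\|A_n)\le D|\partial G_n|\log(1+\beta)=o(|V_n|).$$
By (4.4), $\mu$ maximizes $\Phi$, and so $\mu=\nu_\beta$. □

4.3. *Finite approximations.* We approximate the arboreal gas by a dynamics with local rules, run for a bounded time.

LEMMA 4.3. *Fix $D$, $\beta$ and $\eta>0$. One can assign to each finite graph $\Lambda$ with degrees at most $D$ a random spanning forest $X(\Lambda)$ with the following properties. If $\Lambda$ has $N$ vertices and $A$ is its arboreal gas, then $W(X(\Lambda),A)\le\eta N$. If $\Lambda_n$ converges locally, then so does $X(\Lambda_n)$.*

PROOF. Join all vertices of $\Lambda$ to a new vertex by edges of activity $\varepsilon>0$. The marginal of the resulting forest measure on the edges of $\Lambda$ is
$$\pi(F)\propto\beta^{|F|}\prod_T(1+\varepsilon|T|),$$
where $T$ runs over the trees of $F$ and $|T|$ counts vertices. The product lies between $1$ and $(1+\varepsilon)^N$, so $\pi(F)\le e^{\varepsilon N}\mathbb P(A=F)$. Applying (4.1) to functions that ignore the new edges shows that (4.1) holds for this $\pi$ too.

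Let $X_t$ start from the empty forest, lose each edge at rate $1$, and gain each edge $e$ at rate $r_e(F)=\pi(F+e)/\pi(F)$. Write $T_v$ for the tree containing $v$, and put $x_v=(1+\varepsilon|T_v|)^{-1}$. For an edge $e$ with endpoints $u$ and $v$,
$$r_e(F)=\beta\,(x_u+x_v-x_ux_v)\,\mathbf 1\{T_u\ne T_v\}\le\beta.\tag{4.5}$$

The chain is reversible for $\pi$. If $g$ is the density of $X_t$, then $\operatorname{Ent}_\pi g$ decreases at a rate equal to the right side of (4.1) with $\Psi(x)$ replaced by $(x-1)\log x$. Since $(x-1)\log x\ge\Psi(x)$,
$$\operatorname{KL}(X_t\|\pi)\le-e^{-t}\log\pi(\varnothing)\le e^{-t}D\beta N .$$
Together with (4.2), this gives
$$W(X_t,A)\le2N\sqrt{e^{-t}D\beta+\varepsilon}.$$
Fix $\varepsilon$ and $t$ so that the right side is at most $\eta N/2$.

Suppose that adding one edge to $F$ merges the trees $T$ and $T'$. By (4.5), the sum over $e$ of the absolute changes in $r_e$ is at most
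$$\beta D\sum_{v\in T\cup T'}x_v\le2\beta D/\varepsilon .$$
Passing through $F\cap F'$, we deduce that any two forests satisfy
$$\sum_e|r_e(F)-r_e(F')|\le\frac{2\beta D}\varepsilon\,|F\triangle F'|.\tag{4.6}$$

Define rates $r_e^R$ by replacing $x_v$ with $0$ in (4.5) whenever $|T_v|>R$. Then $|r_e^R-r_e|\le2\beta/(\varepsilon R)$. Moreover, $r_e^R$ is determined by the edges within distance $R$ of $e$. Indeed, it vanishes when both endpoints lie in large trees, whether or not those trees coincide.

Let $X_t^R$ be the chain with these rates, also started from the empty forest. Couple it to $X_t$ using common deletion clocks and common insertion clocks of rate $\beta$ with uniform marks. By (4.6), the function $m(s)=\mathbb E|X_s\triangle X_s^R|$ satisfies
$$m(0)=0,\qquad m'(s)\le\frac{2\beta D}{\varepsilon}\,m(s)+\frac{\beta DN}{\varepsilon R}.$$
By Gronwall's inequality, we can choose $R$ independently of $\Lambda$ so that $m(t)\le\eta N/2$. Set $X(\Lambda)=X_t^R$.

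The state of an edge at time $t$ can depend on the graph beyond distance $(\ell+1)(R+1)$ only through a time-ordered chain of $\ell$ clock rings, each within distance $R+1$ of the next. Such a chain has probability at most $(Ct)^\ell/\ell!$, where $C=C(D,\beta,R)$. Hence the law of $X(\Lambda)$ near a vertex is uniformly approximated by functions of finite neighborhoods of that vertex. This proves local convergence. □

PROOF OF THEOREM 1.3. Let $\varphi$ be a bounded function of the ball of a fixed radius in a rooted graph with a marked forest. Its average over roots changes by at most $C_\varphi/N_n$ when one edge of the forest is changed. By Lemma 4.3, the expectation of this average for $A_n$ is within $C_\varphi\eta$ of a convergent sequence. As $\eta$ is arbitrary, $A_n$ converges locally.

In particular, $\varrho_n(\beta)=\mathbb E|A_n|/N_n$ converges. Since $\varrho_n(\beta)\le D\beta/2$, dominated convergence applies to
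$$N_n^{-1}\log Z_\beta(\Lambda_n)=\int_0^\beta\varrho_n(s)\,\frac{ds}s .$$
Interleaving two sequences with the same local limit shows that both limits depend only on that local limit and on $\beta$.

For the second part, choose $\beta$ by Lemma 4.2. By (4.3) and (4.2),
$$H(A_n)-H(F_n)=\operatorname{KL}(F_n\|A_n)+o(N_n)\ge\frac{W(F_n,A_n)^2}{4N_n}+o(N_n).$$
This is the entropy bound. If the left side is $o(N_n)$, then $W(F_n,A_n)=o(N_n)$, so $F_n$ and $A_n$ have the same local limit. □
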